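# Bordism and local constants for central values of symplectic L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a symplectic Galois representation of a function field of odd characteristic, with coefficients in a finite field. For unramified $V$, Abdurrahman and Venkatesh proposed a cohomological formula for the central $L$-value modulo squares, and proved it under restrictions. They asked whether, for ramified $V$, the defect in the formula is a product of local invariants.

We prove that it is, for arbitrary ramification, wild included. The local invariants are canonical trivializations of Kim's arithmetic Chern–Simons torsors. We construct them by a bordism method resembling the one that Joyce and Upmeier use to orient moduli spaces. We compute them for semistable representations, and deduce an analogue in every rank of Waldspurger's theorem on quadratic twists.

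## 1 Introduction

The sign in the functional equation of a self-dual $L$-function is a product of local signs [4]. An $L$-function of symplectic type has a second discrete invariant, its central value modulo squares. This paper proves a product formula for it over function fields.

Fix a finite field $k$ with $q$ elements and odd characteristic $p$, and a finite field $\ell$ of odd characteristic $\ell_0\ne p$. Write the group $A=\ell^\times/(\ell^\times)^2\cong\mathbb Z/2$ additively, and write $[a]$ for the class of $a\in\ell^\times$.

A *curve* is smooth and proper, but need not be connected. We put $e(X)=\chi(X,\mathcal O_X)$. A *symplectic sheaf* is a lisse sheaf $V$ of $\ell$-vector spaces of rank $2r$ with a perfect alternating pairing $\omega:V\times V\to\ell(1)$. An example is the $\ell_0$-torsion of a principally polarized abelian scheme.

Let $X$ be a curve over $k$, and $V$ a symplectic sheaf on a dense open set $j:U\to X$. Write $H^i=H^i(X_{\bar k},j_*V)$ and let $F$ be geometric Frobenius, so that
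$$L(X,V,T)=\prod_i\det(1-TF\mid H^i)^{(-1)^{i+1}}.$$
Poincaré duality gives an $F$-invariant symmetric form $b$ on $H^1$, and the central point is $T=1$. Let $E\subset H^1$ be the generalized $1$-eigenspace of $F$, and define
$$L^*(X,V)=[\det(1-F\mid E^\perp)]+[\det b|_E]+[\det(-F\mid H^0)].\tag{1.1}$$
If $1$ is not an eigenvalue of $F$ on $H^*$, this is $[L(X,V,1)]$. Otherwise it plays the role of the leading coefficient times the regulator.

An étale Chern class attaches to $V$ a $3$-cocycle $\kappa(V)$ with values in $A$. Over a local field $K$, its trivializations form an $A$-torsor $\mathcal T(K,V)$. This has a distinguished element $\tau^{\rm ur}$ when $V$ is unramified. Given elements $\tau_v\in\mathcal T(K_v,V)$, almost all equal to $\tau^{\rm ur}$, one has an *arithmetic Chern–Simons invariant* $CS(X,V;\tau)\in A$; see §2.2.

For everywhere unramified $V$, Abdurrahman and Venkatesh [1] express $L^*$ in terms of $CS$, under hypotheses recalled below. In [1, §1.3.7] they raise the following problem, and suggest a connection with Kim's theory [12].

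**Question 1.1.** For ramified $V$, is the difference between $L^*$ and $CS$ a sum of local invariants?

Our main result answers this. All local fields below are $k$-algebras, and isomorphisms between them are $k$-linear.

**Theorem 1.2.** *To every local field $K$ and symplectic sheaf $V$ on $\operatorname{Spec}K$ one can attach a canonical element $\tau(K,V)\in\mathcal T(K,V)$, such that:*

**(a)** *$\tau(K,V)$ is preserved by isomorphisms of $(K,V)$.*

**(b)** *$\tau(K,V)=\tau^{\rm ur}$ if $V$ is unramified.*

**(c)** *For every curve $X$ over $k$ and symplectic sheaf $V$ on a dense open set,*
$$L^*(X,V)=r\,e(X)[q]+CS\bigl(X,V;(\tau(K_v,V))_v\bigr).\tag{1.2}$$

When inertia acts through a group of odd order, $\mathcal T(K,V)$ has a distinguished element $\tau^{\rm odd}$ generalizing $\tau^{\rm ur}$. Put $t(K,V)=\tau(K,V)-\tau^{\rm odd}\in A$. If this holds at all places, (1.2) becomes
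$$L^*(X,V)=r\,e(X)[q]+CS(X,V;\tau^{\rm odd})+\sum_vt(K_v,V).$$

Write $K=k_v((u))$. By Katz and Gabber [11, Th. 1.4.1], $V$ has a canonical extension $V^u$ to $\mathbb G_m$ over $k_v$. It is tame at $\infty$, and its geometric monodromy group is the image of inertia.

**Theorem 1.3. (a)** *Suppose the image of inertia has odd order, with prime-to-$p$ part $n$. For any irreducible $f\in k_v[z]$ of degree $n$,*
$$t(K,V)=L^*(\mathbb P^1_{k_v},f^*V^u)+r[k_v:k][q].$$

**(b)** *Suppose $(\gamma-1)^2=0$ on $V$ for all $\gamma$ in the inertia group $I$, and let $N:V\to V(-1)$ be the monodromy operator. Let $Q$ be the representation of $\operatorname{Gal}_k$ induced from $V/V^I$, with the symmetric form $\beta(x,y)=\omega(x,Ny)$. Let $Q_1$ be the generalized $1$-eigenspace of $F$ on $Q$. Then*
$$t(K,V)=[\det(1-F\mid Q_1^\perp)]+[\det\beta|_{Q_1}].$$

In (b) the sign of $b$ is normalized as in §6.2. This sign affects (1.1) only when $\dim E$ is odd. For an elliptic curve with reduction type $I_m$ at a rational place, $\ell_0\nmid m$, part (b) gives $[\pm m]$ in the split case and $[2]$ in the nonsplit case.

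The next result is an analogue of Waldspurger's theorem [18], for any rank and any ramification.

**Corollary 1.4.** *Let $\eta,\eta'$ be quadratic characters of the function field of a connected curve $X$, with conductors of degrees $d,d'$. Suppose they have the same restriction to $K_v$ wherever $V$ is ramified, and that $1$ is not an eigenvalue of $F$ on the cohomology of $V\otimes\eta$ or $V\otimes\eta'$. Then*
$$q^{r(d-d')/2}\,\frac{L(X,V\otimes\eta,1)}{L(X,V\otimes\eta',1)}\quad\text{is a square in }\ell.$$

**Remark 1.5. (a)** In [1] the sheaf is everywhere unramified, with geometric monodromy all of $\operatorname{Sp}_{2r}(\ell)$. It is also assumed that $\#\ell\equiv\pm1$ and $q\equiv1 \pmod 8$, and that $q$ is a square modulo $\ell_0$ and prime to $\#\operatorname{Sp}_{2r}(\ell)$. We use their topological theorem. We also use their strategy of transporting it along Hurwitz spaces, which they credit to Sawin. Their arithmetic theorem is not used.

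**(b)** It is also suggested in [1] that the local invariants should refine local $\varepsilon$-factors. Suppose $V=N\oplus N^\vee(1)$ is hyperbolic and inertia has odd order. By Lemma 3.1, the $L^*$-term in Theorem 1.3(a) is then the square class of $\det(-F\mid R\Gamma(j_*f^*N^u))$, which Deligne's product formula [4] expresses by local $\varepsilon$-factors. We do not prove a comparison in general. Nor do we claim that (a)–(c) of Theorem 1.2 characterize $\tau$ when inertia has even order.

Our method resembles that of Joyce and Upmeier [10]. They encode an orientation problem as a monoidal functor from a bordism category to $\mathbb Z/2$-torsors. The obstruction to trivializing it lives on closed manifolds, and is controlled by bordism groups of a classifying space.

Here local fields take the place of boundaries, curves with symplectic sheaves take the place of bordisms, and $\mathcal T$ takes the place of the orientation torsor. We define $\tau$ by choosing a null-bordism. For tame boundaries this works after lifting to characteristic zero, since the first and second oriented bordism groups of $B\operatorname{Sp}_{2r}(\ell)$ vanish for $r\ge2$.

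Wild boundaries cannot be treated by the same lifting and gluing. We first reduce to hyperelementary monodromy by an induction theorem of Dress [5], much as Deligne [4] uses Brauer induction. We then remove the wild ramification in a family over $\mathbb A^1$.

Sections 2 and 3 give background and tools. Section 4 treats tame ramification, §5 treats wild ramification, and §6 proves the results above.

## 2 Background from Algebra and Topology

### 2.1 Spinor norms

Let $(H,b)$ be a nondegenerate symmetric bilinear space over $\ell$. The spinor norm $\operatorname{sp}:\operatorname O(H)\to A$ sends the reflection in $v$ to $[2b(v,v)]$. If a group $\Pi$ acts on $H$ by isometries, define a character $\theta(H):\Pi\times\{\pm1\}\to A$ by
$$\theta(H)(\sigma,1)=\operatorname{sp}(\sigma),\qquad\theta(H)(\sigma,-1)=\operatorname{sp}(\sigma)+[\det b].$$
For any representation $N$, write $[\det N]$ for the character $(\sigma,\pm1)\mapsto[\det(\pm\sigma\mid N)]$.

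The character $\theta$ is additive in orthogonal sums. If $N\subset H$ is invariant and isotropic, then
$$\theta(H)=\theta(N^\perp/N)+[\det N].\tag{2.1}$$
This holds because unipotent elements have odd order, and $\operatorname{diag}(a,a^{-1})$ on a hyperbolic plane has spinor norm $[a]$. If $E$ is the generalized $1$-eigenspace of $\sigma$, Zassenhaus' formula [19] gives
$$\theta(H)(\sigma,-1)=[\det(1-\sigma\mid E^\perp)]+[\det b|_E].\tag{2.2}$$

For a field $K$, put $\mathsf H(K)=\operatorname{Hom}(\operatorname{Gal}_K\times\{\pm1\},A)=H^1(K,A)\oplus A$. Restriction to a regular extension of $K$ is injective. For a curve $X$ over $K$ and a symplectic sheaf $V$ on a dense open set, define
$$s(X,V)=\theta(H^1)+[\det H^0]\in\mathsf H(K).$$
Over $k$, equation (2.2) shows that $L^*(X,V)=s(X,V)(F,-1)$.

### 2.2 Chern–Simons torsors

Let $\kappa\in H^3(\operatorname{GL}_{2r}(\ell),A)$ be Soulé's component [16] of the second étale Chern class. Its restriction to $\operatorname{Sp}_{2r}(\ell)$ is the class $c_{\rm et}$ of [1]. Fix a cocycle representing it. A symplectic sheaf $V$ has a $\operatorname{GSp}_{2r}(\ell)$-torsor of frames, and so gives an étale cocycle $\kappa(V)$.

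A *trivialization* is a cochain with coboundary $\kappa(V)$, taken modulo coboundaries. A local field $K$ has $H^3(K,A)=0$ and $H^2(K,A)=A$, so trivializations over $K$ form an $A$-torsor $\mathcal T(K,V)$ [3, 12].

If inertia has odd order, $V$ factors through an extension of $\operatorname{Gal}_{k_v}$ by a group of odd order. This extension has $H^2=H^3=0$, so it carries a unique trivialization. Its pullback is $\tau^{\rm odd}$, written $\tau^{\rm ur}$ in the unramified case.

Let $S=X\setminus U$, and choose $\tau_v\in\mathcal T(K_v,V)$ for $v\in S$. Then $(\kappa(V),\tau)$ defines a class in $H^3_c(U,A)$. Its trace in $H^1(k,A)=A$ is $CS(X,V;\tau)$. It has the following properties.

- Adding $a\in A$ to one $\tau_v$ adds $a$ to $CS$.
- Enlarging $S$, with $\tau^{\rm ur}$ at the new places, does not change $CS$.
- Pulling back $V$ and $\tau$ along a separable cover of degree $d$ multiplies $CS$ by $d$.

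Since $H^1$ and $H^2$ of $\operatorname{Sp}_{2r}(\ell)$ with coefficients in $A$ vanish, a class in $H^3(\operatorname{GSp}_{2r}(\ell),A)$ that vanishes on $\operatorname{Sp}_{2r}(\ell)$ is inflated along the multiplier. Hence $\kappa(V\oplus\ell\oplus\ell(1))-\kappa(V)$ comes from $\operatorname{Spec}k$, which has $H^2=H^3=0$. This identifies the torsors $\mathcal T$ of $V$ and $V\oplus\ell\oplus\ell(1)$, preserving $CS$. Also $L^*(X,\ell\oplus\ell(1))=e(X)[q]$ by (2.1). So in constructing $\tau$ **we may assume $r\ge2$**.

### 2.3 Surfaces over a classifying space

Put $G_0=\operatorname{Sp}_{2r}(\ell)$. As $r\ge2$ and $\ell_0$ is odd, $H_1(G_0,\mathbb Z)=H_2(G_0,\mathbb Z)=0$ by [17]. Equivalently, $\Omega_1^{\rm SO}(BG_0)=\Omega^{\rm SO}_2(BG_0)=0$.

**Theorem 2.1** (Livingston [13], Dunfield–Thurston [6, §6]; see also [15]). *Let $G$ be a finite group and $\Sigma$ a closed oriented surface of sufficiently large genus. Every homomorphism $\pi_1\Sigma\to G$ is trivial on some embedded one-holed torus. The orbits of the pointed mapping class group on surjections $\pi_1\Sigma\to G$ are classified by $H_2(G,\mathbb Z)$.*

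We need the version with one boundary circle.

**Lemma 2.2.** *Let $\gamma\in G_0$. For large $g$, the mapping class group of $\Sigma_{g,1}$, fixing the boundary, has exactly one orbit on surjections $\pi_1\Sigma_{g,1}\to G_0$ with boundary holonomy $\gamma$.*

*Proof.* Let $R_g(\gamma)$ be the finite set of orbits. It is nonempty for large $g$ since $G_0$ is perfect, and it is a point for $\gamma=1$ and large $g$ by Theorem 2.1. Boundary connected sum gives an associative product. Let $h$ be the one-holed torus with trivial holonomy.

For large $g$, the map $x\mapsto xh$ from $R_g(\gamma)$ to $R_{g+1}(\gamma)$ is onto. Indeed, applying the pigeonhole principle to the partial products of commutators gives a subsurface of large genus whose one boundary circle has trivial holonomy. It contains a copy of $h$ by Theorem 2.1.

For large $m$, the unique $w\in R_m(1)$ is represented by a homomorphism killing the meridians of all $m$ handles. If $x$ is surjective, we can drag a foot of each of these handles around a loop in $x$ that cancels its holonomy. Hence $xw=xh^m=wx$.

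Now let $x,x'\in R_g(\gamma)$, and choose $y\in R_{m-g}(\gamma^{-1})$ with $m$ large. Then $yx'=w=xy$, so $xh^m=xyx'=x'h^m$. Thus the stabilization maps are eventually surjective, and eventually identify any two elements. The lemma follows. $\square$

**Theorem 2.3** (Abdurrahman–Venkatesh [1, Th. 2.1 and §1.1]). *Let $V$ be a $G_0$-local system on a closed oriented surface $\Sigma$ with $H^0(\Sigma,V)=0$. Let $\phi$ be an orientation-preserving automorphism of $(\Sigma,V)$, with mapping torus $M_\phi$. Then $\det(\phi\mid H^1)=1$ and $\operatorname{sp}(\phi\mid H^1)=\langle\kappa(V),[M_\phi]\rangle$.*

The first assertion is the evenness of the semicharacteristic in [1], since $\det\phi=(-1)^{\operatorname{rank}(\phi-1)}$. It makes the normalization of the spinor norm irrelevant here.

## 3 Spinor norms of perverse sheaves

Let $C$ be a proper reduced scheme of dimension one over a separably closed field, with an action of a Galois group $\Pi$. We work with $\Pi$-equivariant perverse sheaves of $\ell$-vector spaces.

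Call $\mathcal P$ *orthogonal* if it has a self-duality $\mathcal P\cong D\mathcal P$ with the same symmetry as that of $j_*V[1]$. Then $H^0(\mathcal P)$ is an orthogonal space, and we put $s(\mathcal P)=\theta(H^0\mathcal P)+[\det H^{-1}\mathcal P]$.

**Lemma 3.1.** *If $\mathcal N\subset\mathcal P$ is isotropic, then $s(\mathcal P)=s(\mathcal N^\perp/\mathcal N)+[\det R\Gamma(\mathcal N)]$.*

*Proof.* Put $\mathcal P'=\mathcal N^\perp/\mathcal N$, and note that $\mathcal P/\mathcal N^\perp=D\mathcal N$. Define $N\subset H^0\mathcal P$ and $N'\subset H^0\mathcal P'$ by the exact sequences
$$0\to H^{-1}\mathcal N\to H^{-1}\mathcal P\to H^{-1}(\mathcal P/\mathcal N)\to H^0\mathcal N\to N\to0,$$
$$0\to H^{-1}\mathcal P'\to H^{-1}(\mathcal P/\mathcal N)\to H^{-1}(D\mathcal N)\to N'\to0.$$
By duality, the images of $B=H^0(\mathcal N^\perp)$ in $H^0\mathcal P$ and $H^0\mathcal P'$ are $N^\perp$ and $N'^\perp$. The maps defining $N$ and $N'$ factor through $B$, so both subspaces are isotropic.

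The two forms pull back to the same form on $B$. Hence $N^\perp/N\cong B/\operatorname{rad}B\cong N'^\perp/N'$, and (2.1) gives
$$\theta(H^0\mathcal P)+\theta(H^0\mathcal P')=[\det N]+[\det N'].$$
Now take determinants of the two sequences, and use $H^{-1}(D\mathcal N)=(H^1\mathcal N)^\vee$. $\square$

**Lemma 3.2.** *Let $\mathcal P$ be orthogonal, and equal to $V[1]$ outside a finite invariant set $\Sigma$ containing the singular points. Let $\tilde C$ be the normalization of $C$. Then*
$$s(\mathcal P)=s(\tilde C,V)+\sum_{x\in\Sigma/\Pi}\lambda_x,$$
*where $\lambda_x$ depends only on the restriction of $\mathcal P$ to the henselization at $x$. It is zero if $\mathcal P$ has no nonzero subobject supported at $x$.*

*Proof.* Let $\mathcal N$ be the largest subobject supported on $\Sigma$, and $\mathcal N_0$ the radical of the form on $\mathcal N$. Then $\mathcal N_0^\perp/\mathcal N_0$ is the orthogonal sum of $\mathcal N/\mathcal N_0$ and a sheaf $\mathcal P_1$ with no subobject supported on $\Sigma$.

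Being self-dual, $\mathcal P_1$ has no such quotient either, so it is the intermediate extension of $V[1]$. Lemma 3.1 gives the formula, with $\lambda_x$ the contribution of $x$ to $[\det\mathcal N_0]+\theta(\mathcal N/\mathcal N_0)$. $\square$

**Proposition 3.3.** *Let $R$ be a henselian discrete valuation ring with perfect residue field, in which $2\ell_0$ is invertible. Let $C\to\operatorname{Spec}R$ be proper and flat, with generic fibre a curve $C_\eta$ and reduced special fibre $C_0$. Let $V$ be a symplectic sheaf on a smooth open subscheme meeting $C_0$ in the complement of a finite set $\Sigma$. Then in $\mathsf H(\operatorname{Frac}R)$,*
$$s(C_\eta,V)=s(\tilde C_0,V)+\sum_{x\in\Sigma}\lambda_x.$$
*Here $\lambda_x$ depends only on $(C,V)$ over the henselization at $x$. It vanishes if, étale locally at $x$, the pair $(C,V)$ is a constant family.*

*Proof.* Nearby cycles preserve perversity, and commute with duality and proper pushforward [8, §4]. Apply Lemma 3.2 to the nearby cycles of $j_*V[1]$. For a constant family these are the intermediate extension. $\square$

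## 4 Bordism of tame boundaries

### 4.1 Boundaries and fillings

**Definition 4.1.** Let $B$ be the spectrum of a field or of the Witt ring $W(k)$, with $2\ell_0$ invertible. A *tame boundary* $\mathfrak b$ over $B$ consists of:

- a finite étale scheme $D\to B$, and a locally constant positive integer $n$ on $D$, invertible on $B$;
- a symplectic sheaf $V$ on the gerbe $\mathcal G=B\mu_n\times D$;
- a trivialization $\tau$ of $\kappa(V)$ on $\mathcal G$.

The *opposite* boundary $\mathfrak b^{\rm op}$ is obtained by inverting $\mu_n$.

A *filling* of $\mathfrak b$ is a curve $X$ over $B$ containing $D$, with a symplectic sheaf on the stack $\mathcal X$ of $n$th roots of $D$, and an identification of the residual gerbe and its sheaf with $(\mathcal G,V)$.

For a filling, $(\kappa(V),\tau)$ is a class in $H^3(\mathcal X,\mathcal G;A)=H^3_c(X\setminus D,A)$. Write $c\in H^1(B,A)$ for its trace. With $\chi$ the cyclotomic character modulo $\ell_0$, put
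$$\Lambda(X)=s(X,V)+c+r\,e(X)[\chi]\in H^1(B,A)\oplus A.$$
This makes sense over $W(k)$, and commutes with base change, since the cohomology of $j_*V$ is lisse in tame families [7, Exp. XIII].

**Lemma 4.2.** *Over a field $K$ of characteristic zero, every tame boundary has a filling over a regular extension of $K$. If $D=\operatorname{Spec}K$, it can be chosen geometrically connected, of any large genus, with geometric monodromy $G_0$. The datum $\tau$ plays no role here.*

*Proof.* Suppose $D=\operatorname{Spec}K$. Consider the moduli space of such fillings of genus $g$, equipped with a nonzero tangent vector at the marked point that neutralizes the gerbe. It is finite étale over the moduli space of curves with a tangent vector.

Its geometric components are the orbits in Lemma 2.2. So for large $g$ it is smooth and geometrically connected, and we take its function field. For general $D$, take the Weil restriction along $D\to\operatorname{Spec}K$ of an affine open subset of this space. $\square$

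### 4.2 Bordism invariance in characteristic zero

**Proposition 4.3.** *If $K$ has characteristic zero and $D=\emptyset$, then $\Lambda(X)=0$.*

*Proof.* In Steps 1–3, $X$ is geometrically connected of genus $g$.

*Step 1.* Suppose $V$ is pulled back from $K$. Then $c=0$ and $H^1=H^1(X_{\bar K},\ell)\otimes V$. Galois acts on the two factors by similitudes with multipliers $\chi^{-1}$ and $\chi$.

Symplectic groups are generated by elements of odd order, so in computing $\operatorname{sp}$ we may replace these similitudes by $\operatorname{diag}(1,\chi^{\mp1})$. Then (2.1) gives $\theta(H^1)=gr[\chi]$. Also $[\det H^0]=r[\chi]$, so $\Lambda=0$.

*Step 2.* Let $\mathcal H_g$ be the $\mathbb Q$-stack of genus $g$ curves with a symplectic sheaf of geometric monodromy $G_0$. For large $g$ it is geometrically connected, by Theorem 2.1. The universal family gives $\Lambda\in H^1(\mathcal H_g,A)\oplus A$.

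A loop in $\mathcal H_g(\mathbb C)$ defines a mapping torus, so by Theorem 2.3 the first component of $\Lambda$ vanishes over $\mathbb C$. Therefore $\Lambda$ is pulled back from $\mathsf H(\mathbb Q)$. In particular, any two points of $\mathcal H_g$ over the same field have the same $\Lambda$.

*Step 3.* After a regular extension, $X$ has a rational point $x$. After another, Lemma 4.2 with $n=1$ gives a pointed curve $(Y,y)$ of large genus, with a sheaf $W$ of geometric monodromy $G_0$ and an isomorphism $W_y\cong V_x$. Let $V'$ be the sheaf on $X$ pulled back from the Galois module $V_x$.

Join $x$ to $y$, and smooth the node to obtain $C$ over $K[[t]]$. The pairs $(V,W)$ and $(V',W)$ extend to lisse sheaves on $C$, isomorphic near the node. Both have geometric monodromy $G_0$ on $C_\eta$, by [7, Exp. X]. So they have the same $\Lambda$, by Step 2.

The trace commutes with specialization, so in both cases $c(C_\eta)=c(X)+c(Y)$. Proposition 3.3 gives the same formula for $s$, up to a term $\lambda$ common to both cases. Hence $\Lambda(X,V)=\Lambda(X,V')$, which is zero by Step 1.

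*Step 4.* For general $X$, the value $\Lambda(1,-1)$ is a sum over geometric components, and so vanishes. Suppose $\sigma$ permutes $d$ components cyclically. Their contribution to $s(\sigma,1)$ is the value of $s$ at $(\sigma^d,1)$ on one of them, plus $d-1$ times the contribution of a transposition.

A transposition contributes $[\det b]+\dim H^0\cdot[-1]$, computed on one component. This is $s(1,-1)=0$. So $s$ is the corestriction of the corresponding class over the field of constants. The same is true of $c$ and $e(X)[\chi]$, and the result follows. $\square$

**Proposition 4.4.** *For each tame boundary $\mathfrak b$ over a field $K$ of characteristic zero, there is a unique $\varepsilon(\mathfrak b)\in\mathsf H(K)$ whose restriction equals $\Lambda(X)$ for every filling $X$ over an extension of $K$. It is additive in disjoint unions, and commutes with field extension.*

*Proof.* Let $X$ and $Y$ be fillings of $\mathfrak b$ and $\mathfrak b^{\rm op}$ over $K$. Gluing their root stacks along $\mathcal G$ gives a balanced twisted nodal curve $\mathcal C_0$ with a symplectic sheaf.

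Deformations of such curves are unobstructed [2, 14]. So $\mathcal C_0$ has a smoothing $\mathcal C$ over $K[[t]]$ with local model $[\{uv=t\}/\mu_n]$ at each node. As $\mathcal C$ is proper, the sheaf extends to it. Near the nodes the extension is pulled back from $\mathcal G$, so the local model with its sheaf depends only on $\mathfrak b$.

Let $C$ be the coarse space. The trivialization $\tau$ lifts $\kappa$ to a class in $H^3(\mathcal C_0,\mathcal G;A)$, which maps to $H^3(C_0,A)=H^3(C,A)$. By proper base change, the resulting class pulls back to $\kappa$ on $\mathcal C$. Hence $c(C_\eta)=c(X)+c(Y)$. Also $e(C_\eta)=e(X)+e(Y)-\deg D$.

Propositions 3.3 and 4.3 now show that $\Lambda(X)+\Lambda(Y)$ depends only on $\mathfrak b$. By Lemma 4.2, a filling $Y$ exists after a regular extension. So any two fillings of $\mathfrak b$ over the same field have the same $\Lambda$.

Choose a filling over a regular extension $K'$. The two pullbacks of its $\Lambda$ to $K''=\operatorname{Frac}(K'\otimes_KK')$ agree. As $\operatorname{Gal}_{K''}$ surjects onto $\operatorname{Gal}_{K'}\times_{\operatorname{Gal}_K}\operatorname{Gal}_{K'}$, the class descends to $K$. The remaining assertions follow by comparing fillings over a common regular extension. $\square$

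### 4.3 Tame local constants in characteristic $p$

**Definition 4.5.** Let $V$ be tame over a local field $K$, and let $\tau\in\mathcal T(K,V)$. The cohomology $H^*(K,A)$ is the colimit of the cohomology of the residual gerbes of the $n$th root stacks, for $n$ prime to $p$. So for sufficiently divisible $n$, the pair $(V,\tau)$ descends to a tame boundary over $k$.

This boundary lifts uniquely to $W(k)$, giving a boundary $\mathfrak b$ over $K_0=\operatorname{Frac}W(k)$. Let $\varphi\in\operatorname{Gal}_{K_0}$ be a lift of $F$ fixing $\sqrt p$, and put
$$\varepsilon(\tau)=\varepsilon(\mathfrak b)(\varphi,-1)\in A.$$

All such $\varphi$ act alike on quadratic extensions of $K_0$. Two descents of $\tau$ agree at a higher level $n$, and raising the level of a filling does not change $\Lambda$. So $\varepsilon(\tau)$ is well defined.

Changing $\tau$ by a class in $H^2(\mathcal G,A)$ changes $c$ by the corestriction of its residue, for any filling. Hence $\varepsilon(\tau+a)=\varepsilon(\tau)+a$. If $V$ is unramified, filling by $\mathbb P^1$ with a constant sheaf shows that $\varepsilon(\tau^{\rm ur})=0$.

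For any $(X,V)$ over $k$, with arbitrary ramification, write
$$\Delta(X,V;\tau)=L^*(X,V)+CS(X,V;\tau)+r\,e(X)[q].$$

**Proposition 4.6.** *If $V$ is tame at every place of $S$, then $\Delta(X,V;\tau)=\sum_{v\in S}\varepsilon(\tau_v)$.*

*Proof.* For suitable $n$, the curve $X$ is a filling of a tame boundary over $k$, and $\Delta=\Lambda(X)(F,-1)$. The pair $(X,S)$ lifts to $W(k)$. The sheaf lifts to the root stack of the lift, by properness. Apply Proposition 4.4 to the generic fibre. $\square$

The quantities $\Delta$ and $\sum_v\varepsilon(\tau_v)$ are unchanged by an extension of $k$ of odd degree $d$. Indeed, both are values of $A$-valued characters, and $(F,-1)^d=(F^d,-1)$.

## 5 Wild ramification

**Definition 5.1.** A *matching* on $(X,V)$ is a partition $S=S_m\amalg S_t$ with $V$ tame at $S_t$, together with a division of $S_m$ into pairs $\{v,v'\}$ and isomorphisms $(K_v,V)\cong(K_{v'},V)$. Choose $\tau$ compatible with these isomorphisms, and put
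$$\delta(X,V)=\Delta(X,V;\tau)+\sum_{v\in S_t}\varepsilon(\tau_v).$$
This is independent of $\tau$, and unchanged by extensions of $k$ of odd degree.

**Theorem 5.2.** *For every matching, $\delta(X,V)=0$.*

If $V$ is tame everywhere this follows from Proposition 4.6, as matched places contribute equal terms.

In general, we first extend $k$ so that $q$ has $2$-power order in $\ell^\times$. Then $V$ and the matching come from a torsor $P$ under the group $G\subset\operatorname{GSp}_{2r}(\ell)$ of elements whose multiplier has $2$-power order.

For matched places, choose rational functions $u_v,u_{v'}$ that are uniformizers and correspond to high precision. By Krasner's lemma, the isomorphism $K_v\to K_{v'}$ with the given action on residue fields and with $u_v\mapsto u_{v'}$ still identifies the torsors. It also identifies the henselizations. We use it only when comparing local contributions to $s$.

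### 5.1 Hyperelementary monodromy

Call a group *hyperelementary* if it is an extension of a $2$-group by a cyclic group of odd order.

**Proposition 5.3.** *Theorem 5.2 holds if $V$ and the matching come from a torsor $P$ under a hyperelementary subgroup $H\subset G$.*

*Proof.* Write $H=C\rtimes H'$ with $C\cong\mathbb Z/p^m$ and $\#H'$ prime to $p$. Put $P'=P/C$ and $P_0=P'\times^{H'}H$. The multiplier is trivial on $C$, so every $H$-torsor lifting $P'$ defines a symplectic sheaf. Let $V_0$ be the one defined by $P_0$. It is tame and inherits a matching, so $\delta(X,V_0)=0$.

*Step 1. Reduction to a comparison of spinor norms.* Enlarge $S_t$ so that $U$ is affine. Lifts of $P'$ are classified by $H^1(U,C_{P'})$, where $C_{P'}$ is the twist of $C$ by $P'$. At $v\in S_t$ the class of $P$ is unramified. After a constant extension of $p$-power degree we may assume it is zero there.

As $H^*(H,A)=H^*(H',A)$, we may take $\kappa|_H$ to be inflated from $H'$. Then $CS$, and the terms $\varepsilon(\tau_v)$ for $v\in S_t$, are the same for $V$ and $V_0$. It remains to prove that $s(X,V)=s(X,V_0)$.

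*Step 2. Polar parts.* For a ring or ideal $R$ with an $H'$-action, put $M(R)=(W_m(R)\otimes C)^{H'}$. Let $\wp$ be the Witt vector Frobenius minus the identity. If $P'=\operatorname{Spec}R$, Artin–Schreier–Witt theory gives $H^1(U,C_{P'})=M(R)/\wp M(R)$. Choose $f\in M(R)$ representing $P$.

Let $v\in S$, with a rational uniformizer $u_v$ chosen as above if $v\in S_m$. The tame torsor $P'$ over $K_v=k_v((u_v))$ extends canonically to a Kummer-type torsor over $\mathbb G_{m,k_v}$. Its algebra $B$ over $K_v$ splits equivariantly as $B^-\oplus B^+$. Here $B^-$ consists of the functions on the extended torsor that are regular over $\infty$, and $B^+$ of the elements vanishing over $0$.

By induction on $m$ we have $M(B)=M(B^-)\oplus M(B^+)$, and $\wp$ is bijective on $M(B^+)$. Let $f_v$ be the component of $f$ in $M(B^-)$. It defines an $H$-torsor on $\mathbb G_{m,k_v}$, with sheaf $W_v$. Up to isomorphism, this depends only on the restriction of $P$ to $k_v((u_v))$. Let $W_{v,0}$ be the sheaf defined by $0\in M(B^-)$.

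*Step 3. Scaling.* Put $X^\dagger=X\amalg\coprod_{v\in S}\mathbb P^1_{k_v}$. Let $t$ be the coordinate on $\mathbb A^1$, and $\langle t\rangle$ its Teichmüller lift. The elements $\langle t\rangle f$ and $\langle t\rangle f_v$ define a symplectic sheaf on $(U\amalg\coprod_v\mathbb G_{m,k_v})\times\mathbb A^1$. Its fibres at $t=1$ and $t=0$ are $(V,(W_v))$ and $(V_0,(W_{v,0}))$.

Apply Proposition 3.3 to $X^\dagger\times\mathbb A^1$ at any closed point $t_0\in\mathbb A^1$. There are two kinds of local term.

- The function $u_v$ identifies the henselizations along $v\times t_0$ and $0\times t_0$. The components of $\langle t\rangle(f-f_v)$ lie in the radical of the normalized $H'$-cover. By Hensel's lemma this element is in the image of $\wp$. So the two sheaves are locally isomorphic, and their local terms cancel.
- Near $\infty\times t_0$, the element $\langle t\rangle f_v$ is regular on the normalized cover, so it is étale locally in the image of $\wp$. The family is locally constant, and the local term is zero.

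Let $\sigma\in\mathsf H(k(t))$ be the invariant $s$ of the generic fibre. We have shown that $\sigma$ is unramified at every $t_0$, and specializes there to the invariant of the fibre. As $p$ is odd, $H^1(\mathbb A^1_k,A)=H^1(k,A)$, so $\sigma$ is constant. Comparing $t=0$ and $t=1$ gives
$$s(X,V)+s(X,V_0)=\sum_{v\in S}\bigl(s(\mathbb P^1_{k_v},W_v)+s(\mathbb P^1_{k_v},W_{v,0})\bigr).$$
For $v\in S_t$ we have $W_v\cong W_{v,0}$. The terms for $v\in S_m$ cancel in pairs. So the right side is zero. $\square$

### 5.2 An induction theorem

Let $GW(G)$ be the Grothendieck ring of orthogonal $\ell[G]$-modules, modulo the relations $[M]=[N^\perp/N]+[N\oplus N^\vee]$ for isotropic submodules $N$. The next lemma is a case of Dress induction [5]. We include a proof of the form we need.

**Lemma 5.4.** *There are integers $a_H$, indexed by hyperelementary subgroups $H\subset G$, and an odd integer $d$, such that:*

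**(a)** *$\sum_Ha_H\operatorname{Ind}_H^G1=d\cdot1$ as complex characters;*

**(b)** *$\sum_Ha_H[\ell^{G/H}]\equiv[\ell]$ modulo $2\,GW(G)$, where $\ell^{G/H}$ has its standard form.*

*Proof.* Let $J$ be the kernel of the forgetful map from $GW(G)$ to the Grothendieck group of $\ell[G]$-modules. We show that $J^2=0$.

The group $GW(G)$ is generated by forms on simple modules and by hyperbolic modules on simple modules. So $J$ is generated by differences of two symmetric forms on one simple module $M$. Such forms are isometric unless the adjoint involution on the field $\ell'=\operatorname{End}M$ is trivial. In that case the difference is a trace $\operatorname{tr}_{\ell'/\ell}((1-\langle a\rangle)[M])$ with $a\in\ell'^\times$.

By the projection formula, a product of two such elements is a sum of traces of multiples of $(1-\langle a\rangle)(1-\langle a'\rangle)$. This class vanishes over any finite field, so $J^2=0$.

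Solomon's theorem [9, Th. 8.10] gives a virtual $G$-set $w$ with hyperelementary stabilizers whose character is an odd constant $d_0$. Its image in $GW(G)$ is $d_0+x$ with $x\in J$. Then $w^2$ has hyperelementary stabilizers, character $d_0^2$, and image $d_0^2+2d_0x$. Take the $a_H$ to be the coefficients of $w^2$. $\square$

### 5.3 Proof of Theorem 5.2

Consider a $G$-torsor $P$ defining a symplectic sheaf $V$ on $X\setminus S$, over $k$ or over a field of characteristic zero. Let $X_H$ be the smooth compactification of $P/H$. An orthogonal $G$-module $M$ gives a symplectic sheaf $V\otimes M$, and $s(X_H,V)=s(X,V\otimes\ell^{G/H})$.

Let $N\subset M$ be isotropic. Apply Lemma 3.1 to $j_*(V\otimes N)[1]\subset j_*(V\otimes M)[1]$, and then apply Lemma 3.2. This shows that
$$s(X,V\otimes M)+s(X,V\otimes N^\perp/N)+s\bigl(X,V\otimes(N\oplus N^\vee)\bigr)$$
is a sum of local terms, as the determinant of $R\Gamma(j_*(V\otimes N))$ occurs twice. Fix an expression of Lemma 5.4(b) in terms of the defining relations of $GW(G)$. We obtain
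$$s(X,V)+\sum_Ha_H\,s(X_H,V)=\sum_{v\in S}\lambda_v,\tag{5.1}$$
where $\lambda_v$ depends only on $P$ over the punctured henselization at $v$.

By Lemma 5.4(a), $\sum_H a_H[G:H]=d$ and $\sum_H a_He(X_H)=d\,e(X)$. For the second equality, note that $2e(X_H)$ is the Euler characteristic of the $H$-invariants in the $\mathbb Q_{\ell_0}$-cohomology of the compactification of $P$. Give $X_H$ the pulled-back trivializations, so that its trace class is $[G:H]$ times that of $X$. As $d$ is odd, (5.1) also holds with $\Lambda$ in place of $s$ for fillings. Over $k$ it gives
$$\Delta(X,V;\tau)+\sum_Ha_H\,\Delta(X_H,V;\tau)=\sum_{v\in S}\lambda_v(F,-1).\tag{5.2}$$

Now take the matched pair $(X,V)$ of Theorem 5.2. The terms $\lambda_v$ for $v\in S_m$ cancel. To evaluate the others, lift the tame boundary at $S_t$ to characteristic zero, and choose a filling $Y$ by Lemma 4.2. Then $Y_H$ fills the lift of the boundary of $X_H$ above $S_t$.

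The terms $\lambda_v$ for $Y$ specialize to those for $X$. To see this, compute both on the Kummer extension of the boundary, which is defined over $W(k)$. Nearby cycles along $\operatorname{Spec}W(k)$ are exact and commute with duality. By Abhyankar's lemma they commute with $j_*$ on the tame sheaves involved. So they carry the construction in Lemmas 3.1 and 3.2 from one characteristic to the other.

Applying the $\Lambda$-version of (5.1) to $Y$, and using Proposition 4.4, we find
$$\sum_{v\in S_t}\lambda_v(F,-1)=\sum_{v\in S_t}\Bigl(\varepsilon(\tau_v)+\sum_Ha_H\sum_{w\mid v}\varepsilon(\tau_w)\Bigr),$$
where $w$ runs over places of $X_H$. Together with (5.2), this gives $\delta(X,V)=\sum_Ha_H\,\delta(X_H,V)$.

On $X_H$, the sheaf and the induced matching come from an $H$-torsor. So every term on the right vanishes by Proposition 5.3. $\square$

## 6 Proofs of the results in §1

### 6.1 Proof of Theorem 1.2

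For tame $V$, define $\tau(K,V)$ to be the unique $\tau$ with $\varepsilon(\tau)=0$. This proves (b), by Definition 4.5.

For general $V$, choose a uniformizer $u$, and let $\tau_\infty$ be the constant just defined for the tame sheaf $V^u$ at $\infty$. Define $\tau(K,V)$ to be the unique $\tau$ with
$$\Delta\bigl(\mathbb P^1_{k_v},V^u;(\tau,\tau_\infty)\bigr)=0.\tag{6.1}$$
For tame $V$ the two definitions agree, by Proposition 4.6.

Suppose $(K,V)\cong(K',V')$, and choose any uniformizers $u,u'$. Apply Theorem 5.2 to the disjoint union of $(\mathbb P^1,V^u)$ and $(\mathbb P^1,V'^{u'})$, matched at $0$. This shows that the isomorphism takes $\tau(K,V)$ to $\tau(K',V')$. So the definition is independent of $u$, and (a) holds.

For (c), apply Theorem 5.2 to $X\amalg\coprod_{v\in S}\mathbb P^1_{k_v}$, with the Katz–Gabber extensions on the lines and with $v$ matched to $0\in\mathbb P^1_{k_v}$. By (6.1) the lines contribute zero. Hence $\Delta(X,V;(\tau(K_v,V))_v)=0$, which is (1.2). $\square$

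### 6.2 Proof of Theorem 1.3

By construction, an extension $k'/k$ of odd degree replaces $t(K,V)$ by an equal sum of terms $t(K_w,V)$ over the factors of $K\otimes_kk'$. It also leaves the right sides of (a) and (b) unchanged, when these are summed in the same way. So we may assume that $f$ has $n$ distinct roots in $k_v$.

The sheaf $W=f^*V^u$ is unramified at $\infty$. At each root of $f$ its local datum is isomorphic to $(K,V)$. Its monodromy factors through an extension of $\operatorname{Gal}_{k_v}$ by a group of odd order.

The unique trivialization of $\kappa$ on this extension is global, and restricts to $\tau^{\rm odd}$ at each place. So $CS(\mathbb P^1,W;\tau^{\rm odd})=0$, and (1.2) reads
$$L^*(\mathbb P^1_{k_v},W)=r[k_v:k][q]+n\,t(K,V).$$
As $n$ is odd, this proves (a).

For (b), we may assume $N\ne0$. Then inertia is tame with image of order $n=\ell_0$. Work on one geometric component, and let $\gamma_1,\dots,\gamma_n$ be the standard loops about the roots. They all act by the same element $\gamma$. The subspace $T=(\gamma-1)V$ is isotropic and fixed pointwise, and $T^\perp=V^I$.

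A class in $H^1(\mathbb P^1,j_*W)$ is represented by a cocycle with $\gamma_i\mapsto(\gamma-1)x_i$, where $x_i\in V/V^I$. Such a cocycle is a homomorphism to $T$, so the only constraint is $\sum x_i=0$. The coboundaries are the diagonal vectors.

The local trivializations $x_i$ lift this class to cohomology with compact support. When we pair it with another such class $(x_i')$, only the image of the lift with coefficients in $V/T^\perp$ matters. That image is the boundary of $(x_i)$. Hence the pairing is $\pm\sum_i\beta(x_i,x_i')$, with a sign depending only on the conventions for cup product and trace. We normalize $b$ so that this sign is $+$.

Summing over geometric components, we get $H^1=Q_{\rm diag}^\perp/Q_{\rm diag}$ inside $Q^{\oplus n}$. Here the diagonal is isotropic because $n=0$ in $\ell$. The identification is Galois equivariant, since it is given by residues. So
$$\theta(H^1)=\theta(Q)+[\det Q],\qquad[\det H^0]=r[k_v:k][\chi]+[\det Q].$$
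Part (a) now gives $t(K,V)=\theta(Q)(F,-1)$, and (b) follows from (2.2). $\square$

### 6.3 Proof of Corollary 1.4

Let $X_\eta\to X$ be the double cover defined by $\eta$, so that $e(X_\eta)=2e(X)-d/2$. With the trivializations pulled back from $X$, its Chern–Simons invariant is zero, since the degree is even.

At places where $V$ is unramified, the pulled-back trivializations are the canonical ones. At the other places, their difference from the canonical ones depends only on $V$ and $\eta$ over $K_v$. Hence (1.2) gives
$$L^*(X_\eta,V)+L^*(X_{\eta'},V)=\tfrac12r(d-d')[q].$$
The pushforward of $V$ from $X_\eta$ is the orthogonal sum of $V$ and $V\otimes\eta$, with their pairings multiplied by $2$. The first summand is the same for $\eta$ and $\eta'$, so its contributions cancel. The second summands contribute $[L(X,V\otimes\eta,1)]$ and $[L(X,V\otimes\eta',1)]$. $\square$

## References

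[1] A. Abdurrahman and A. Venkatesh, *Symplectic $L$-functions and symplectic Reidemeister torsion (mod squares)*, arXiv:2303.13436.

[2] D. Abramovich, A. Corti and A. Vistoli, *Twisted bundles and admissible covers*, Comm. Algebra 31 (2003), 3547–3618.

[3] H.-J. Chung, D. Kim, M. Kim, J. Park and H. Yoo, *Arithmetic Chern–Simons theory II*, arXiv:1609.03012.

[4] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, pages 501–597 in Lecture Notes in Math. 349, Springer, 1973.

[5] A.W.M. Dress, *Induction and structure theorems for orthogonal representations of finite groups*, Ann. of Math. 102 (1975), 291–325.

[6] N.M. Dunfield and W.P. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006), 457–521.

[7] A. Grothendieck, *Revêtements étales et groupe fondamental (SGA 1)*, Lecture Notes in Math. 224, Springer, 1971.

[8] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994), 9–57.

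[9] I.M. Isaacs, *Character theory of finite groups*, Academic Press, 1976.

[10] D. Joyce and M. Upmeier, *Bordism categories and orientations of moduli spaces*, arXiv:2503.20456.

[11] N.M. Katz, *Local-to-global extensions of representations of fundamental groups*, Ann. Inst. Fourier 36 (1986), 69–106.

[12] M. Kim, *Arithmetic Chern–Simons theory I*, arXiv:1510.05818.

[13] C. Livingston, *Stabilizing surface symmetries*, Michigan Math. J. 32 (1985), 249–255.

[14] M. Olsson, *(Log) twisted curves*, Compos. Math. 143 (2007), 476–494.

[15] E. Samperton, *Schur-type invariants of branched $G$-covers of surfaces*, arXiv:1709.03182.

[16] C. Soulé, *K-théorie des anneaux d'entiers de corps de nombres et cohomologie étale*, Invent. Math. 55 (1979), 251–295.

[17] R. Steinberg, *Generators, relations and coverings of algebraic groups, II*, J. Algebra 71 (1981), 527–543.

[18] J.-L. Waldspurger, *Sur les coefficients de Fourier des formes modulaires de poids demi-entier*, J. Math. Pures Appl. 60 (1981), 375–484.

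[19] H. Zassenhaus, *On the spinor norm*, Arch. Math. 13 (1962), 434–451.
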